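\documentclass[12pt]{article}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Colorful discretization of the uniform norm and the colorful Carath\'eodory problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
One-sided discretization of the uniform norm is studied in the case where every sampling point has to be taken from its own prescribed set. The method gives two results in combinatorial convexity. The first is a deterministic polynomial-time algorithm for the colorful Carath\'eodory problem in $\R^d$ with $2d$ color classes. Previously, a quasi-polynomial algorithm was known for about $d^2\log d$ classes. As a consequence, with $d+1$ classes one can capture the origin in polynomial time using at most two points of each color, instead of $\lceil\e d\rceil$ points. One can also find in polynomial time a Tverberg partition with at least half of the number of parts guaranteed by Tverberg's theorem. The second result is that the colorful Helly theorem for the diameter and the colorful quantitative Steinitz theorem hold with the optimal number $2d$ of colors and a loss of order $d^2$.
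\end{abstract}

{\it MSC classification:} Primary 52A35, 68U05; Secondary 41A17, 90C05.

\section{Introduction}
\label{I}

Estimates of the uniform norm of a function from a finite dimensional space by a few of its values have attracted much attention in recent years. We prove an estimate of this type and solve two problems of combinatorial convexity. We first recall a related result and fix the terminology.

Let $X_N$ be an $N$-dimensional space of real continuous functions on a compact set $\Omega$. Let $u_1,\dots,u_N$ be its orthonormal basis with respect to some probability measure, and put $w:=(u_1^2+\dots+u_N^2)^{1/2}$. Thus, $w^{-1}$ is the Christoffel function. Kosov and Temlyakov \cite[Theorem 2.3]{KT} found $m\le C_1N$ points such that
\begin{equation}\label{I1}
|f(x)|\le C_2\,w(x)\max_{1\le j\le m}|f(\xi^j)|\qquad \forall f\in X_N,\ \forall x\in\Omega .
\end{equation}
They combined this with the theorem of Kiefer and Wolfowitz \cite{KW}: a measure which maximizes the Gram determinant satisfies $w\le\sqrt N$. Indeed, a point at which $w$ is larger can be used to increase the determinant. A similar interplay between $w$ and a determinant appears below under a combinatorial restriction on the points.

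Suppose that several sets, called {\it color classes}, are given. Elements of different classes are always regarded as different. A set is called {\it colorful} if it consists of elements of the classes, at most one from each.

{\bf The colorful Carath\'eodory problem.} Given finite sets $Q_1,\dots,Q_m$ in $\Q^d$ with $0\in\conv Q_j$ for all $j$, find a colorful set $S$ with $0\in\conv S$.

B\'ar\'any \cite{Bar} proved that $S$ exists if $m\ge d+1$. The study of the complexity of finding it was started by B\'ar\'any and Onn \cite{BO}. Their algorithm is fast when the points have comparable lengths and every $\conv Q_j$ contains a ball around the origin which is not too small. For $m=d+1$ the problem belongs to PPAD$\,\cap\,$PLS \cite{MMSS}. Mulzer and Stein studied its two natural relaxations and proved the following.

\begin{Theorem}[\cite{MS}]\label{IT1}
For $m=d+1$ and every fixed $\e>0$ one can find in polynomial time a set which has at most $\lceil \e d\rceil$ points of each color and contains the origin in its convex hull. For $m\ge Cd^2\log d$ a colorful set with this property can be found in $d^{O(\log d)}$ arithmetic operations, the classes being of size at most $d+1$.
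\end{Theorem}

{\bf The colorful diameter problem.} Let $\cF_1,\dots,\cF_m$ be finite families of convex sets in $\R^d$, each having an intersection of diameter at most $1$. Find $K_j\in\cF_j$ such that the diameter of $K_1\cap\dots\cap K_m$ is small.

Here $m\ge 2d$ is necessary. The case of $2d$ equal families goes back to B\'ar\'any, Katchalski and Pach \cite{BKP}. In this case the bound $2d^2$ was proved in \cite{AAK}, and a bound of the same order for the dual problem, the quantitative Steinitz theorem, was proved in \cite{IN}. Colorful versions with more families are given in \cite{Sob} and \cite{DS}. Theorems with $2d$ colors are very recent. One for the diameter is due to Ivanov and Nasz\'odi (see the discussion in \cite{Iv1}). Steinitz-type theorems were proved by Ivanov \cite{Iv1}, \cite{Iv2}; for instance, the radius obtained in \cite{Iv1} is $(3d)^{-2d^2}$.

The goal of this paper is to solve the following two problems, which to the best of our knowledge have remained open.

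{\bf Problem 1.} Can the colorful Carath\'eodory problem be solved in polynomial time if polynomially many classes are given? Can it be solved with $d+1$ classes if a bounded number of points of each color is allowed?

{\bf Problem 2.} Does the colorful diameter problem with $2d$ families admit a bound which is polynomial in $d$?

All the answers are positive. We now describe the results.

In Section \ref{A} we prove a one-sided discretization inequality with $2N$ points taken from $2N$ prescribed sets. It solves Problem 2 with the bound $9d(d+1)$, for an arbitrary norm, and gives the colorful Steinitz theorem with the radius $(17d(d+1))^{-1}$.

In Section \ref{B} we turn the argument into an algorithm and prove our main result, Theorem \ref{BT1}: {\it for $m=2d$ the colorful Carath\'eodory problem can be solved in deterministic polynomial time}. Consequently, the number $\lceil\e d\rceil$ in Theorem \ref{IT1} can be replaced by $2$. This solves Problem 1.

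In Section \ref{T} we deduce that $n$ points in $\Q^d$ can be partitioned in polynomial time into more than $n/(2d+2)$ parts whose convex hulls have a common point. Section \ref{C} discusses the origins of the method and its limitations.

Both proofs rest on the same observation. We split a discrete measure into a basis, which carries the determinant, and a remainder, which makes the mean equal to zero. A point where $w$ is large need not enter the basis at once. Instead, we reward the integral of (a variant of) $w$ over the remainder. This reward is linear in the weights. Hence the remainder can always be reduced to $N$ points, and this keeps a color available for the next point. Once the reward is of order $N$, it is traded for an increase of the determinant.

\section{Discretization with points from prescribed sets}
\label{A}

In this section $X_N$ is an $N$-dimensional space of real functions on an arbitrary set $\Omega$, equipped with an arbitrary norm $\|\cdot\|$. For a function $b\colon\Omega\to\R$ and $S\subset\Omega$ we denote
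$$
P(S):=\{f\in X_N\colon f(\xi)\le b(\xi)\ \ \forall \xi\in S\}.
$$
The diameter of the empty set is $0$. We need the colorful Helly theorem of Lov\'asz.

\begin{Theorem}[see \cite{Bar}]\label{AT0}
Let $n+1$ finite nonempty families of convex sets in $\R^n$ be given. If any $n+1$ sets, one from each family, have a common point, then all the sets of one of the families have a common point.
\end{Theorem}

The main result of this section is the following.

\begin{Theorem}\label{AT1}
Let $\Omega_1,\dots,\Omega_{2N}$ be finite nonempty subsets of $\Omega$ such that $\diam P(\Omega_j)\le1$ for all $j$. Then there are points $\xi^j\in\Omega_j$ such that
$$
\diam P(\{\xi^1,\dots,\xi^{2N}\})\le 3eN(N+1).
$$
\end{Theorem}

\begin{proof}
Passing to labelled copies, we assume that the classes $\Omega_j$ are disjoint. There are finitely many colorful sets, and adding points to $S$ decreases $P(S)$. So it suffices to find, for each $D>1$, a colorful $S$ with $\diam P(S)\le 3eDN(N+1)$. We may assume that $P(S)\ne\emptyset$ for all colorful $S$.

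We replace $b$ by $b+\e$, where $\e>0$ is so small that
\begin{equation}\label{A1}
\diam P(\Omega_j)<D,\qquad j=1,\dots,2N.
\end{equation}
This is possible. An empty polyhedron stays empty for small $\e$ by the Farkas lemma, and for a nonempty bounded polyhedron the enlarged ones are compact and decrease to it as $\e\to0$. It suffices to prove the bound for the new function $b$. Let $\mu$ be a nonnegative measure on a colorful set $S$ such that
\begin{equation}\label{A2}
\int f\,d\mu=0\qquad\forall f\in X_N.
\end{equation}
Some $f\in X_N$ satisfies $f\le b-\e$ on $S$, and therefore
\begin{equation}\label{A3}
c:=\int b\,d\mu\ge\e\mu(S).
\end{equation}

Put $L:=3(N+1)$ and $R:=DL/2$. We write $\delta_\xi$ both for the unit mass at $\xi$ and for the functional $f\mapsto f(\xi)$. A {\it configuration} consists of a colorful set $S$, weights $s\colon S\to[0,\infty)$, and a basis $a_1,\dots,a_N$ of the dual space $X_N^*$. Each $a_k$ is declared to be of one of two types:
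\begin{itemize}
\item {\it proper}: $a_k=t_k\delta_{\eta^k}$ with specified $\eta^k\in S$ and $t_k>0$;
\item {\it auxiliary}: $a_k$ is any functional of norm at most $1/R$.
\end{itemize}
We require that the measure
$$
\mu:=\sum_{k\ \rm proper}t_k\delta_{\eta^k}+\sum_{\xi\in S}s(\xi)\delta_\xi
$$
satisfy \eqref{A2}. Let $u_1,\dots,u_N\in X_N$ be the basis dual to $a_1,\dots,a_N$. With the determinant taken in fixed coordinates, we set
$$
W(x):=\max_{k}|u_k(x)|,\qquad
\Lambda:=\sum_{\xi\in S}s(\xi)W(\xi),\qquad
\Delta:=|\det(a_1,\dots,a_N)|,
$$
$$
\Psi:=\ln\Delta+\min\{\Lambda/L,1\}-c .
$$
Note that replacing $a_k$ by a functional $a$ multiplies $\Delta$ by $|a(u_k)|$.

Configurations exist: take $s=0$ and all $a_k$ auxiliary. We have $\Delta\le C(1+\mu(S))^N$ with $C$ independent of the configuration. Thus, by \eqref{A3}, on a set $\{\Psi\ge{\rm const}\}$ all weights are bounded and $\Delta$ is bounded away from zero. There are finitely many choices of $S$, of the types, and of the points $\eta^k$. Hence $\Psi$ attains its maximum. We study the maximizers in four steps.

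\smallskip
{\bf Step 1.} {\it Every maximizer satisfies $\Lambda<L$.}
Assume that $\Lambda\ge L$. Keeping $S$ and the basis fixed, minimize $c$ over all $s\ge0$ which satisfy \eqref{A2} and give the same value of $\Lambda$. This linear program has $N+1$ equations and is bounded by \eqref{A3}. So we may assume that $s$ has at most $N+1$ nonzero values. Then $s(\xi)|u_k(\xi)|\ge3$ for some $\xi$ and $k$. Replace $a_k$ by the proper functional $s(\xi)\delta_\xi$ and set $s(\xi):=0$. After that, if the old $a_k=t_k\delta_{\eta^k}$ was proper, add $t_k$ to $s(\eta^k)$. The measure $\mu$ does not change. So $\Psi$ increases by at least $\ln3-1>0$, a contradiction.

\smallskip
From now on we fix a maximizer for which $\supp s$ has the smallest size, and we assume that $S=\supp\mu$.

\smallskip
{\bf Step 2.} {\it The functionals $\delta_\xi$, $\xi\in\supp s$, are linearly independent.}
Otherwise, there is a linear dependence $\sigma$ between them with a negative coefficient. Consider the weights $s+\tau\sigma$. The quantity $\Lambda/L-c$ is affine in $\tau$. By Step 1 it has a local maximum at $\tau=0$, so it is constant. Increase $\tau$ until one of the weights vanishes. As long as $\Lambda\le L$, the configuration remains a maximizer, so by Step 1 the value $\Lambda=L$ is never reached. We arrive at a maximizer with smaller $\supp s$, a contradiction.

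\smallskip
{\bf Step 3.} {\it All the functionals $a_k$ are proper.}
Assume that $a_1$ is auxiliary. Then $1=a_1(u_1)\le\|u_1\|/R$, that is,
\begin{equation}\label{A4}
\|u_1\|\ge R.
\end{equation}
Let $r$ be the rank of $\{\delta_\xi\}_{\xi\in S}$ in $X_N^*$. By Step 2 we have $|S|\le N-1+r$. Hence we can fix $N-r+1$ classes which do not meet $S$. Let $T$ consist of one point from each of them. Then $S\cup T$ is colorful.

We keep the auxiliary functionals fixed and vary the numbers $t_k$ and $s(\xi)$, $\xi\in\supp s\cup T$, starting from $s=0$ on $T$. If $t_k$ is multiplied by a number, then $u_k$ is divided by this number, and the other functions $u_i$ do not change. For each $\xi$ fix an index $k(\xi)$ such that $W(\xi)=|u_{k(\xi)}(\xi)|$ at the maximizer. By Step 1, near the maximizer the smooth function
$$
\widetilde\Psi:=\ln\Delta+\frac1L\sum_\xi s(\xi)|u_{k(\xi)}(\xi)|-c
$$
does not exceed $\Psi$, and at the maximizer it is equal to $\Psi$. So it has a local maximum there under the constraints \eqref{A2} and $s\ge0$. The constraints are linear, so Lagrange multipliers exist. This means that there is $g\in X_N$ with the following property: if $y$ is one of our variables and $\xi$ is the point which carries it, then
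$$
\frac{\partial\widetilde\Psi}{\partial y}+g(\xi)\le0,\qquad\text{with equality if } y>0 .
$$
The equalities prescribe the values of $g$ on $S$. These values do not depend on $T$, because $s=0$ on $T$. Thus, $g$ belongs to an affine subspace $A\subset X_N$ of dimension $N-r$, which is the same for all $T$. The inequalities for $\xi\in T$ say that $g$ belongs to the convex sets
$$
H_\xi:=\{f\in A\colon f(\xi)+W(\xi)/L\le b(\xi)\}.
$$
Since $T$ was arbitrary, Theorem \ref{AT0} applied in $A$ gives a class $\Omega_j$ and a function $f$ which lies in $H_\xi$ for all $\xi\in\Omega_j$. Then $f\pm u_1/L\in P(\Omega_j)$. By \eqref{A4} we obtain $\diam P(\Omega_j)\ge2R/L=D$, which contradicts \eqref{A1}.

\smallskip
{\bf Step 4.} {\it The estimate of the diameter.}
Multiply all the weights by $\theta>0$. By Step 3 this multiplies $\Delta$ by $\theta^N$ and $c$ by $\theta$, and it preserves $\Lambda$. Since $\theta=1$ is optimal, $c=N$.

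Next, replace $a_k$ by an auxiliary functional $a$ with $a(u_k)=\|u_k\|/R$, and add $t_k$ to $s(\eta^k)$. The measure $\mu$ does not change, so $\Psi$ changes by at least $\ln(\|u_k\|/R)-1$. Therefore $\|u_k\|\le eR$ for all $k$.

Now let $f\in P(S)$. The function $b-f$ is nonnegative on $S$, and its integral with respect to $\mu$ equals $c=N$. So the numbers $y_k:=t_k(b(\eta^k)-f(\eta^k))$ are nonnegative and their sum is at most $N$. We have
$$
f=\sum_{k=1}^Nt_kf(\eta^k)u_k=\sum_{k=1}^Nt_kb(\eta^k)u_k-\sum_{k=1}^Ny_ku_k .
$$
On the right, the first sum does not depend on $f$, and the second one has norm at most $eRN$. Thus, $\diam P(S)\le2eRN=3eDN(N+1)$.
\end{proof}

\begin{Remark}\label{AR1}
When all $a_k$ are proper, the basis $u_1,\dots,u_N$ is orthonormal with respect to the measure $\sum_kt_k^2\delta_{\eta^k}$. The corresponding function $w$ satisfies $W\le w\le\sqrt N\,W$. So $W$ plays the role of $w$ from \eqref{I1}, and Step 3 is a colorful form of the Kiefer--Wolfowitz argument.
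\end{Remark}

We now derive the discretization inequality. The case of the uniform norm corresponds to $\|\cdot\|$ being a multiple of $\|\cdot\|_\infty$.

\begin{Corollary}\label{AC1}
Let $\Omega_1,\dots,\Omega_{2N}\subset\Omega$ be such that $\|f\|\le\sup_{\Omega_j}f$ for all $f\in X_N$ and all $j$. Then there are points $\xi^j\in\Omega_j$ such that
$$
\|f\|\le17N(N+1)\max_{1\le j\le2N}f(\xi^j)\qquad\forall f\in X_N .
$$
\end{Corollary}

\begin{proof}
By compactness of the unit sphere there are finite sets $\Omega_j'\subset\Omega_j$ with $\|f\|\le1.04\max_{\Omega_j'}f$ for all $f$. Take $b\equiv1$. Then $\diam P(\Omega_j')\le2.08$. Since $2.08\cdot3e<17$, Theorem \ref{AT1}, applied to a multiple of the norm, gives points such that $P(\{\xi^1,\dots,\xi^{2N}\})$ has diameter at most $17N(N+1)$. This set contains $0$, and the inequality follows by homogeneity.
\end{proof}

\begin{Corollary}[Colorful Steinitz theorem]\label{AC2}
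Let $B=-B$ be a convex body in $\R^d$ and let $B\subset\conv Q_j$, $j=1,\dots,2d$. Then there are $v_j\in Q_j$ such that
$$
\frac1{17d(d+1)}\,B\subset\conv\{v_1,\dots,v_{2d}\}.
$$
\end{Corollary}

\begin{proof}
Apply Corollary \ref{AC1} to the linear functions on $\R^d$ with the norm $\|f\|=\max_Bf$, and compare the support functions.
\end{proof}

\begin{Corollary}[Colorful Helly theorem for the diameter]\label{AC3}
Let $\cF_1,\dots,\cF_{2d}$ be finite nonempty families of convex sets in a $d$-dimensional normed space such that $\diam\bigcap\cF_j\le1$ for all $j$. Then there are $K_j\in\cF_j$ with
$$
\diam(K_1\cap\dots\cap K_{2d})\le9d(d+1).
$$
\end{Corollary}

\begin{proof}
Assume the contrary. In each intersection $K_1\cap\dots\cap K_{2d}$ mark two points at a distance greater than $9d(d+1)$. Replace every set by the convex hull of the marked points in it. This preserves both the hypothesis and our assumption. Now every set is an intersection of finitely many half-spaces $\{z\colon v(z)\le\beta\}$. Let $\Omega$ be the set of all pairs $(v,\beta)$ of a linear functional and a number. Regard a vector $z$ as the function $(v,\beta)\mapsto v(z)$, and put $b(v,\beta):=\beta$. Let $\Omega_j$ consist of the pairs which define the members of $\cF_j$. Theorem \ref{AT1} gives $2d$ half-spaces with an intersection of diameter at most $3ed(d+1)<9d(d+1)$. The $j$th of them contains a member of $\cF_j$, a contradiction.
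\end{proof}

\section{A polynomial algorithm for $2d$ color classes}
\label{B}

Polynomial time means time bounded by a polynomial in the binary length of the input. The dimension is not fixed. We use the standard fact (see \cite{Sch}) that a rational linear program in nonnegative variables can be solved in polynomial time, and that an optimal vertex can be found when the optimum is finite.

\begin{Theorem}\label{BT1}
There is a deterministic polynomial-time algorithm which, given finite sets $Q_1,\dots,Q_{2d}\subset\Q^d$ with $0\in\conv Q_j$ for all $j$, finds a colorful set $S$ with $0\in\conv S$.
\end{Theorem}

Here are two immediate consequences.

\begin{Corollary}\label{BC1}
Given at least $d$ finite sets $Q_j\subset\Q^d$ with $0\in\conv Q_j$, one can find in polynomial time a set which has at most two points from each $Q_j$ and contains the origin in its convex hull.
\end{Corollary}

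\begin{proof}
Apply Theorem \ref{BT1} to two copies of each of the sets $Q_1,\dots,Q_d$.
\end{proof}

\begin{Corollary}\label{BC2}
Given finite sets $Q_1,\dots,Q_{2d}\subset\Q^d$ and a nonzero $y\in\Q^d$ with $y\in\cone Q_j$ for all $j$, one can find in polynomial time a colorful set $S$ with $y\in\cone S$.
\end{Corollary}

\begin{proof}
By linear programming find $\alpha_j>0$ with $y\in\conv(\alpha_jQ_j)$. Apply Theorem \ref{BT1} to the sets $\alpha_jQ_j-y$.
\end{proof}

The proof of Theorem \ref{BT1} follows the idea of Section \ref{A}, but it does not use the results of that section.

\medskip
{\bf 1. Configurations.}
We multiply each vector by a positive integer and assume that all coordinates are integers of absolute value at most $U$, $U\ge1$. We also assume that no vector is zero, since otherwise the problem is trivial. We call these vectors {\it colored}, and we add to them $2d$ {\it auxiliary} vectors $\pm e_1,\dots,\pm e_d$, which have no color.

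In this section a {\it configuration} consists of
\begin{itemize}
\item linearly independent vectors $v_1,\dots,v_d$, colored or auxiliary, with weights $t_k\in\{2^i\colon i\in\Z\}$;
\item a nonnegative rational function $s$ on the set of all colored and auxiliary vectors.
\end{itemize}
We require that the set $S$ of colored vectors in $\{v_1,\dots,v_d\}\cup\supp s$ be colorful. We put
$$
\rho:=\sum_{k=1}^dt_kv_k+\sum_vs(v)v,\qquad
\Delta:=|\det(t_1v_1,\dots,t_dv_d)|,
$$
$$
c:=\sum_{k\colon v_k\ \rm auxiliary}t_k+\sum_{v\ \rm auxiliary}s(v).
$$
A configuration is {\it balanced} if $\rho=0$ and the vectors in $\supp s$ are linearly independent. In this case $s$ is determined by its support and by the $t_k$ and $v_k$.

Our aim is to make $\Delta/c^d$ large. The reason is the following lemma. Denote $H:=(dU)^d$. This number bounds every determinant of order at most $d$ with entries in $[-U,U]$.

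\begin{Lemma}\label{BL1}
If a configuration is balanced and $0\notin\conv S$, then $t_k\le Hc$ for all $k$. In particular, $c>0$ and $\Delta\le H^{d+1}c^d$.
\end{Lemma}

\begin{proof}
By the separation theorem the polyhedron $\{x\colon\langle x,v\rangle\ge1\ \forall v\in S\}$ is nonempty. Its minimal face is an affine subspace given by equations $\langle x,v\rangle=1$, where $v$ runs over a linearly independent subset of $S$. By Cramer's rule this face contains a point $x$ with $\|x\|_\infty\le H$. The equality $\langle x,\rho\rangle=0$ shows that the total weight of the colored vectors is at most $Hc$. The total weight of the auxiliary vectors is $c$.
\end{proof}

{\bf 2. Doubling the determinant.}
The next lemma is the core of the algorithm.

\begin{Lemma}\label{BL2}
Let a balanced configuration with $\Delta=\Delta_0$ and $c=c_0>0$ be given. One can find either a colorful set containing the origin in its convex hull, or a balanced configuration with
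$$
\Delta\ge2\Delta_0,\qquad c\le e^{1/(3d)}c_0 .
$$
The running time is polynomial in the binary length of the sets $Q_j$ and of the numbers $t_k$.
\end{Lemma}

\begin{proof}
Let $u_1(x),\dots,u_d(x)$ be the coordinates of $x\in\R^d$ in the basis $t_1v_1,\dots,t_dv_d$. Define the Dirichlet kernel and the function $W$ by
$$
\cD(x,y):=\sum_{k=1}^du_k(x)u_k(y),\qquad W(x):=\max_k|u_k(x)| .
$$
Then $W(x)^2\le\cD(x,x)\le dW(x)^2$. Put
$$
K:=5(d+1),\qquad h:=(8d)^{-5},\qquad\theta:=\frac1{16d},
$$
$$
\Lambda:=\sum_vs(v)W(v),\qquad G:=\frac{\Lambda}{K}-\frac{8d\,c}{c_0}.
$$
For the moment we keep $v_k$ and $t_k$ fixed and change only $s$. Note that $G$ is an affine function of $s$.

As long as $\Lambda<4(d+1)$ and $c>0$, we repeat the following step.
\begin{enumerate}
\item[(i)] Choose a class $Q_j$ which does not meet $S$, and a vector $v\in Q_j$ with $\cD(v,\rho)\le0$. Set $s(v):=h/W(v)$.
\item[(ii)] Consider the polytope of all $s'\ge0$ such that
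$$
\supp s'\subset\supp s,\qquad\sum_vs'(v)v=\sum_vs(v)v,\qquad\Lambda(s')\le K.
$$
Replace $s$ by a vertex of this polytope at which $G$ is maximal.
\end{enumerate}

We check by induction that $|\supp s|\le d$ at the beginning of each step, and that the step can be carried out. The bound holds for the first step, because the given configuration is balanced. Suppose that it holds at the beginning of some step. Since $c>0$, the set $\{v_1,\dots,v_d\}\cup\supp s$ contains an auxiliary vector. So $|S|\le2d-1$, and the class $Q_j$ exists. The vector $v$ exists because $0\in\conv Q_j$. After (i) the set $S$ is still colorful, $|\supp s|\le d+1$, and $\Lambda<4(d+1)+h\le K$. Hence the set in (ii) contains $s$. It is bounded because $W$ is positive on nonzero vectors. If another step follows, then the constraint $\Lambda\le K$ is not active at the chosen vertex. So the support of this vertex is linearly independent and has at most $d$ elements.

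Next we bound the number of steps. Initially $G\ge-8d$. Part (i) increases $\Lambda$ by $h$ and preserves $c$, and part (ii) does not decrease $G$. After each step $\Lambda\le K$, and so $G\le1$. Thus, the number of steps is at most
\begin{equation}\label{B1}
(8d+1)K/h\le90d^2/h .
\end{equation}
The inequalities $G\ge-8d$ and $\Lambda\le K$ also show that after each step
\begin{equation}\label{B2}
c\le\Bigl(1+\frac1{8d}\Bigr)c_0 .
\end{equation}
Part (ii) preserves $\rho$. Part (i) adds $hv/W(v)$ to $\rho$, and by the choice of $v$ this increases $\cD(\rho,\rho)$ by at most $dh^2$. By \eqref{B1}, at all times
\begin{equation}\label{B3}
W(\rho)^2\le\cD(\rho,\rho)\le90d^3h\le\theta^2 .
\end{equation}

Consider the moment when the process stops, possibly after no steps. Then $|\supp s|\le d+1$, and \eqref{B2} and \eqref{B3} hold. Expanding $\rho$ in the basis, we get
\begin{equation}\label{B4}
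\sum_{k=1}^d(1-u_k(\rho))\,t_kv_k+\sum_vs(v)v=0,\qquad |u_k(\rho)|\le\theta .
\end{equation}
If $c=0$, then all vectors with nonzero coefficients in \eqref{B4} are colored. So $0\in\conv S$, and we are done.

Otherwise $\Lambda\ge4(d+1)$. Then there are a vector $v^*$ and an index $i$ with
\begin{equation}\label{B5}
s(v^*)|u_i(v^*)|\ge4 .
\end{equation}
We make three final changes, none of which enlarges $S$.

First, we divide $s$ by $1-\theta$ and then add to each $s(v_k)$ the nonnegative number
$$
\Bigl(\frac{1-u_k(\rho)}{1-\theta}-1\Bigr)t_k .
$$
By \eqref{B4} the new configuration has $\rho=0$. Inequality \eqref{B5} is preserved, and $c$ is multiplied by at most $(1+\theta)/(1-\theta)\le1+2/(15d)$.

Second, let $t^*$ be the power of two with $s(v^*)/2<t^*\le s(v^*)$. We subtract $t^*$ from $s(v^*)$, add $t_i$ to $s(v_i)$, and then replace the pair $(v_i,t_i)$ by $(v^*,t^*)$. This preserves $\rho$ and $c$, and it multiplies $\Delta$ by $t^*|u_i(v^*)|\ge2$.

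Third, among all $s'\ge0$ with $\supp s'\subset\supp s$ and $\sum s'(v)v=\sum s(v)v$ we choose a vertex which minimizes $c$. Its support is linearly independent, so the resulting configuration is balanced. By \eqref{B2} it satisfies
$$
c\le\Bigl(1+\frac1{8d}\Bigr)\Bigl(1+\frac2{15d}\Bigr)c_0\le e^{1/(3d)}c_0 .
$$

It remains to estimate the running time. By \eqref{B1} there are $O(d^7)$ steps. The initial $s$ is the unique solution of a linear system, so $s$ and $c_0$ have polynomial length. The same holds for the functions $u_k$ and the numbers $W(v)$. The vector $\rho$ is always a sum of $O(d^7)$ vectors of the form $hv/W(v)$, so it has polynomial length too. The program in (ii) depends on the previous weights only through $\supp s$ and its right-hand side $\rho-\sum_kt_kv_k$. Hence the lengths of all these programs and of their vertices are bounded by one polynomial. The three final changes are made only once.
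\end{proof}

{\bf Proof of Theorem \ref{BT1}.}
We start with $v_k=e_k$, $t_k=1$, $s(-e_k)=1$, $k=1,\dots,d$, and $s=0$ elsewhere. This configuration is balanced, with $\Delta=1$ and $c=2d$. In each round we test by linear programming whether $0\in\conv S$. If so, we output $S$. If not, then $c>0$ by Lemma \ref{BL1}, and we apply Lemma \ref{BL2}. It gives either a solution or the configuration for the next round.

Suppose that the test fails after $n$ applications of Lemma \ref{BL2}. Then $\Delta\ge2^n$ and $c\le2de^{n/(3d)}$, so Lemma \ref{BL1} yields
$$
2^n\le H^{d+1}(2d)^de^{n/3}.
$$
Since $\ln2-1/3>1/3$, we obtain
$$
n\le n_0:=3\ln\bigl(H^{d+1}(2d)^d\bigr)=O\bigl(d^2\log(2dU)\bigr).
$$
Thus, a solution is found after polynomially many rounds.

Whenever Lemma \ref{BL2} is applied, Lemma \ref{BL1} gives $t_k\le M:=2dHe^{n_0/(3d)}$ for all $k$. Since $1\le\Delta\le Ht_1\cdots t_d$, we also have $t_k\ge H^{-1}M^{1-d}$. The numbers $t_k$ are powers of two, so their lengths are bounded by a polynomial in the length of the input. Hence each round takes polynomial time. \qed

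\section{Tverberg partitions}
\label{T}

A partition of a finite family of points is called a {\it Tverberg partition} if the convex hulls of its parts have a common point. Tverberg \cite{Tv} proved that any $n$ points in $\R^d$ have such a partition into $\lceil n/(d+1)\rceil$ parts. In general this number cannot be increased.

The algorithms for large $d$ give fewer parts. Miller and Sheehy \cite{MiS} obtain $\lceil n/(2(d+1)^2)\rceil$ parts in time $n^{O(\log d)}$. Mulzer and Werner \cite{MW} obtain $\lceil n/(4(d+1)^3)\rceil$ parts in time $d^{O(\log d)}n$. Har-Peled and Zhou \cite{HZ} gave randomized algorithms which are polynomial in both $n$ and $d$ and lose a power of $d$. A random partition combined with the centerpoint algorithm of Cherapanamjeri \cite{Che} gives a number of parts of order $n/(d\log d)$. Theorem \ref{BT1} reduces the loss to the factor $2$.

\begin{Theorem}\label{TT1}
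There is a deterministic polynomial-time algorithm which, given $x_1,\dots,x_n\in\Q^d$, finds a Tverberg partition into
$$
r=\Bigl\lfloor\frac n{2(d+1)}\Bigr\rfloor+1\ \ge\ \frac12\Bigl\lceil\frac n{d+1}\Bigr\rceil
$$
parts, together with a common point of their convex hulls.
\end{Theorem}

\begin{proof}
We use the reduction of Sarkaria \cite{Sar} in the form given in \cite{BO}. We may assume that $r\ge2$. Let $q_1,\dots,q_{r-1}$ be the standard basis of $\R^{r-1}$ and let $q_r:=-q_1-\dots-q_{r-1}$. Put $N:=(d+1)(r-1)$, so that $2N\le n$, and consider the classes
$$
Q_j:=\{(x_j,1)\otimes q_i\colon i=1,\dots,r\}\subset\Q^N,\qquad j=1,\dots,2N.
$$
The vectors of each class sum to zero. Theorem \ref{BT1} and one more linear program give indices $i(j)$ and numbers $\lambda_j\ge0$ such that
$$
\sum_{j=1}^{2N}\lambda_j=1,\qquad\sum_{j=1}^{2N}\lambda_j(x_j,1)\otimes q_{i(j)}=0 .
$$
Let $J_i:=\{j\colon i(j)=i\}$ and $y_i:=\sum_{j\in J_i}\lambda_j(x_j,1)$. Then $\sum_iy_i\otimes q_i=0$, which means that $y_1=\dots=y_r$. The last coordinates of these vectors sum to $1$, so each of them equals $1/r$. Hence the point $p:=r\sum_{j\in J_i}\lambda_jx_j$ does not depend on $i$ and belongs to $\conv\{x_j\colon j\in J_i\}$ for every $i$. We add the points $x_j$, $j>2N$, to the first part.
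\end{proof}

\begin{Remark}
Every closed half-space containing $p$ meets every part, so it contains more than $n/(2d+2)$ of the points. Thus, $p$ is a centerpoint up to the factor $2$, and the partition is a certificate of this which can be checked in polynomial time.
\end{Remark}

\section{Some comments}
\label{C}

We first comment on the sources of the method other than \cite{KW}. Selecting $2d$ vectors as a basis of large determinant together with $d$ vectors given by Carath\'eodory's theorem is standard in quantitative Helly-type theorems (see \cite{BKP}, \cite{AAK}, \cite{IN}). The choice of a vector of an unused color in part (i) of Lemma \ref{BL2} is the step of B\'ar\'any \cite{Bar} and of B\'ar\'any and Onn \cite{BO}. Alternating such steps with changes of the inner product is the principle of the rescaling algorithms for linear programming (see \cite{Bet}, \cite{Chu}, \cite{DVZ}). The cutting plane method of Vaidya \cite{Vai} also uses a determinant in order to keep only $O(d)$ constraints. What we add is the linear reward $\Lambda$. It preserves the progress when the support is reduced, and so $2d$ colors suffice.

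The number $2N$ in Section \ref{A} is optimal. To see this, take the linear functions on $\R^N$ and let all the classes be equal to $\{\pm e_1,\dots,\pm e_N\}$. Also, the factor in Corollary \ref{AC1} cannot be smaller than $N$. Indeed, let $X_N=\{z\in\R^{N+1}\colon\sum_iz_i=0\}$ with the maximum norm, regarded as a space of functions on $\{\pm e_1,\dots,\pm e_{N+1}\}$, and let all the classes be equal to this set. Any $2N$ points miss one of its elements, say $e_1$. The function $z=(N,-1,\dots,-1)$ has norm $N$ and does not exceed $1$ at all the other points. Thus, the best factor lies between $N$ and $17N(N+1)$. We do not determine its order.

Finally, Theorem \ref{BT1} does not answer the question of B\'ar\'any and Onn for exactly $d+1$ classes. That would amount to replacing ``two'' by ``one'' in Corollary \ref{BC1} with $d+1$ sets. Our algorithm is not strongly polynomial either, since the bound on the number of rounds depends on $\log U$.

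\end{document}
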